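# Parallel Counting Does Not Yield Parallel Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sampling reduces to counting in polynomial time, and the parallel cost of the reduction has recently been lowered to $\widetilde O(\sqrt n)$ rounds. Polylogarithmic reductions have been ruled out only for algorithms that treat the counter as a black box. We remove this restriction. We construct explicit subsets of $[q]^n$, with $q\le n^2$, for which constant-depth threshold circuits count the extensions of *every* partial assignment to relative error $2^{-\Omega(n^{1/4})}$, and yet approximate sampling is $\mathsf P$-hard. Consequently, parallel approximate counting implies parallel sampling if and only if $\mathsf P\subseteq\mathsf{RNC}$. We prove companion results for denoising diffusion and for reducing search to decision.

The main construction secret-shares the gates of a circuit at staggered thresholds. A query that opens the secrets in order carries its own proof of correctness. All other queries are handled by *decoys*: a negligible set of extra solutions that outnumber the real ones exactly where the real ones are hard to count.

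## 1 Introduction

For self-reducible problems, approximate counting and approximate sampling are equivalent in polynomial time [JVV86]. The reduction from sampling to counting fixes one coordinate at a time, so it is sequential even when counting is not. Many counting problems are in $\mathsf{NC}$, and Anari, Hu, Saberi and Schild [AHSS21] asked about sampling such structures in parallel. The same issue arises in generative modeling, where a shallow network serves as the counter and is called many times in sequence. We study two forms of counting.

**Autoregressive generation.** A *pinning* $\sigma$ assigns values to an arbitrary subset of the coordinates of $[q]^n$. Counting for a distribution $\mu$ means computing the probability that $X\sim\mu$ agrees with $\sigma$. Ratios of these probabilities are the conditional marginals that an any-order autoregressive model is trained to output.

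**Denoising diffusion.** For $\mu$ on $\mathbb R^n$, let $Y_t=tX+\sqrt t\,G$, where $X\sim\mu$ and $G$ is an independent standard Gaussian vector. Here counting means computing the *Gaussian denoiser*
$$f(t,y)=\mathbb E[X\mid Y_t=y].$$

Anari, Baronio, Chen, Haqi, Koehler, Li and Vuong [ABC+25] showed that $\widetilde O(\sqrt n)$ rounds of parallel queries suffice in both settings, assuming bounded support in the second. They note that polylogarithmic time is the natural goal for problems with parallel counting algorithms.

With oracle access alone, $\widetilde\Omega(n^{1/3})$ rounds are necessary [AGR24]. That lower bound hides the distribution from the algorithm. The hard instance is an affine subspace, and an algorithm that sees its equations samples it in $\mathsf{RNC}$. In the motivating applications nothing is hidden, which leaves the following question.

> Suppose the counter is itself a fast parallel algorithm, and the sampler may inspect its code and its input. Can one then sample in polylogarithmic time?

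The answer is no, unless all of $\mathsf P$ can be parallelized.

**Theorem 1** (Informal, any-order autoregressive sampling). *There is an explicit family of sets $S\subseteq[q]^n$, with $q\le n^2$, such that uniform $\mathsf{TC}^0$ circuits decide membership in $S$ and count the extensions of every pinning to relative error $2^{-\Omega(n^{1/4})}$. Sampling from the uniform distribution on $S$ is $\mathsf P$-hard, even within total variation distance $1-1/\mathrm{poly}(n)$.*

The class $\mathsf{TC}^0$ is a common model for one pass of a transformer [MS23]. Thus a constant-depth denoiser can be essentially perfect on every query while every sampler for its distribution must be deep. The complexity assumption is also necessary.

**Corollary 2.** *Every family of distributions with an $\mathsf{NC}$ approximate counter has an $\mathsf{RNC}$ sampler if and only if $\mathsf P\subseteq\mathsf{RNC}$.*

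Our second result concerns diffusion, with accuracy measured in mean square, as is standard there.

**Theorem 3** (Informal, denoising diffusion). *There is an explicit family of distributions $\mu$ on $[-1,1]^n$ whose Gaussian denoiser is computable in $\mathsf{NC}$ with mean squared error $2^{-n^{\Omega(1)}}$ at every noise level. Sampling from $\mu*\mathcal N(0,I)$ is $\mathsf P$-hard, even within total variation distance $1-1/\mathrm{poly}(n)$.*

Karp, Upfal and Wigderson [KUW88] studied the analogous question for search. They found a maximal independent set of any independence system in $O(\sqrt n)$ rounds of independence queries and proved a polynomial oracle lower bound. This barrier also holds for explicit systems.

**Theorem 4** (Informal, search). *There is an explicit family of independence systems for which testing independence is in $\mathsf{NC}$ and finding any maximal independent set is $\mathsf P$-hard.*

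The formal statements are Theorems 9, 13 and 16.

Several things are not proved here. The counter in Theorem 1 is exponentially accurate but not exact, and its alphabet is polynomial rather than binary. An instance with $n$ coordinates encodes $\Theta(n^{1/4})$ gates, short of the exponent $1/2$ in [ABC+25]. Theorem 3 says nothing about accuracy at atypical query points. Finally, parallel sampling of perfect matchings in general planar graphs remains open. Our results show only that a solution must use more than the existence of an accurate parallel counter.

### 1.1 Related work

The closest work is [AGR24], which gave the first sublinear sampler from counting queries and the oracle lower bound above. Its hard instance, like that of [KUW88], consists of hidden blocks with staggered thresholds. We borrow the staggering from these papers. Oracle lower bounds for diffusion were proved by Xun and Price [XP26] and by Kou and Wang [KW26]. Lower bounds and separations for discrete diffusion appear in [WLLL26, CW26]. These results restrict the sampler's access to the distribution or the form of its steps.

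Teng [Ten95] proved hardness of simulating a particular Markov chain on matchings, which does not exclude other samplers. Liu [Liu25] argued that diffusion with exact scores adds no power to a $\mathsf{TC}^0$ network when a constant number of steps suffices. Theorem 3 gives a contrasting example with $\mathsf{NC}$ denoisers in high dimension. We know of no earlier $\mathsf P$-hardness result for sampling in the presence of a parallel counter for arbitrary pinnings. If only prefixes may be pinned, the point mass on a circuit's computation is a trivial example.

On the positive side, arborescences can be sampled in $\mathsf{RNC}$ [AHSS21], as can transport-stable distributions that admit weighted counting [AHL+23]. The opposite reduction, from counting to sampling, parallelizes for Gibbs distributions [HKL+26].

### 1.2 Techniques

Let $w_1,\dots,w_m$ be the gate values of a circuit. Computing $w$ is $\mathsf P$-hard, but checking a claimed prefix of $w$ takes constant depth. We want a typical sample to reveal $w$, while each counting query depends only on a prefix that the query itself reveals.

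With an exponential alphabet this is easy. Share $w_j$ by Shamir's scheme [Sha79], with a threshold that increases with $j$, and give each coordinate one share of every secret. Any pinning then opens a prefix of the secrets and reveals nothing about the rest. This is a secret version of priority encoding [ABE+96]. However, its symbols have at least $m$ bits, and Remark 12 shows that no linear scheme does better.

We instead give each coordinate a random *label* $j$ and one share of $w_j$ only. A typical pinning contains about equally many shares of each secret, so it still opens a prefix. A worst-case pinning can consist entirely of shares of $w_m$, and its exact count then reveals the circuit's output.

The new idea is to change the solution set so that such counts stop mattering. A pinning that opens $w_k$ but not $w_{k-1}$ has many more labels $k$ than $k-1$. We add decoy solutions that have a slight surplus of label $k$ and carry arbitrary secrets. They form an exponentially small fraction of all solutions. Among the extensions of an unbalanced pinning, however, they are exponentially more numerous than the real solutions, and they can be counted without knowing $w$.

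For diffusion, the noise level replaces the number of pins. We build a code whose secret changes from hidden to decodable within a $1+1/m$ factor in signal-to-noise ratio, and whose posterior is easy to compute. It alternates parity and repetition, following Valiant's amplification [Val84] and polar codes [Ari09].

For search, we use the threshold constraints of [KUW88] and let the $j$th block encode $w_1,\dots,w_j$. A query can treat a block unusually only by correlating with that encoding. List decoding [Sud97, STV01] then extracts the prefix from the query.

## 2 Preliminaries

All circuit classes are uniform. Iterated addition, iterated multiplication and division of integers are in $\mathsf{TC}^0$ [HAB02]. A nonzero solution of a homogeneous linear system over a prime field, if one exists, can be found in $\mathsf{NC}$ [BGH82, Mul87].

A *family* assigns to each input $I$ a distribution $\mu_I$ on $[q]^n$, with $n,q\le\mathrm{poly}(|I|)$. An *$\mathsf{NC}$ approximate counter* computes the probability of any pinning to relative error $\varepsilon$, in time $\mathrm{polylog}(|I|/\varepsilon)$ on $\mathrm{poly}(|I|/\varepsilon)$ processors. An *$\mathsf{RNC}$ sampler* achieves any prescribed inverse polynomial total variation error, in polylogarithmic time on polynomially many processors.

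**Definition 5** (Transcript). A *circuit* $C$ is a list of $m\ge2$ gates, each a constant or the NAND of two earlier gates. Its *transcript* $w\in\{0,1\}^m$ lists the values of the gates. We write $w_{\le j}=(w_1,\dots,w_j)$.

Computing $w_m$ from $C$ is $\mathsf P$-complete [Lad75]. By induction, a string $u$ is a prefix of $w$ exactly when each $u_j$ is the value of gate $j$ on the earlier bits of $u$. This gives the following.

**Proposition 6.** *Given $C$ and $u$, one can test in $\mathsf{TC}^0$ whether $u$ is a prefix of $w$, and if it is a proper prefix, extend it by one bit.*

**Lemma 7.** *Suppose each circuit $C$ has a distribution $\nu_C$ in dimension $n=m^{O(1)}$, and an $\mathsf{NC}$ algorithm recovers $w$ from a sample with probability $1-2^{-\Omega(m)}$. If an $\mathsf{RNC}$ algorithm samples within total variation distance $1-n^{-c}$ of $\nu_C$ for some constant $c$, then $\mathsf P\subseteq\mathsf{RNC}$.*

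*Proof.* For large $m$, sampling and then decoding produces $w$ with probability at least $n^{-c}/2$. Run $O(n^c)$ independent copies and test their outputs by Proposition 6. ∎

### 2.1 Information theory

A *channel* $W$ maps a uniform sign $b$ to a random output $Y$. Put
$$M=\mathbb E[b\mid Y],\qquad \theta(W)=\mathbb E M^2=1-\mathbb E(b-M)^2 .$$
Conditioned on $b$, the output has density $1+bM$ with respect to its unconditional law. We call $W$ *symmetric* if $M$ and $-M$ have the same law. In all our channels $|M|<1$.

The channel $W\otimes R$ sends $b$ independently through both $W$ and $R$. The channel $W\oplus R$ sends a fresh uniform sign $b'$ through $W$ and sends $bb'$ through $R$. We write $W'\preceq W$ if the output of $W'$ is a randomized function of the output of $W$. The Gaussian channel $\Gamma_s$ outputs $sb+\sqrt s\,G$.

**Lemma 8.** *Both operations preserve symmetry. For symmetric channels:*

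1. $\theta(W\oplus R)=\theta(W)\theta(R)$.
2. $\theta(W\otimes R)\le\theta(W)+\theta(R)$.
3. $\theta(W^{\otimes N})\ge N\theta(W)/(1+N\theta(W))$.
4. *If $W'\preceq W$, then* $\theta(W\otimes R)-\theta(W'\otimes R)\ge(1-2\theta(R))\,(\theta(W)-\theta(W'))$.
5. $s/(1+s)\le\theta(\Gamma_s)\le s+s^2$, *and* $\theta(\Gamma_s\otimes\Gamma_{s'})=\theta(\Gamma_{s+s'})$.

The proof is in Section 6.

## 3 Hardness of any-order autoregressive sampling

For $S\subseteq[q]^n$ and a pinning $\sigma$, let $Z(S,\sigma)$ be the number of elements of $S$ that agree with $\sigma$.

**Theorem 9.** *For every circuit $C$ with $m$ gates there is a set $S_C\subseteq[q]^n$, with $n=48m^4$ and $q\le2mn$, that has the following properties.*

1. *Given $C$ and any pinning $\sigma$, a $\mathsf{TC}^0$ algorithm outputs $\widehat Z$ with*
$$(1-2^{-3m})\,Z(S_C,\sigma)\le\widehat Z\le Z(S_C,\sigma).$$
*The output is exact if $\sigma$ pins all coordinates or none.*
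2. *A $\mathsf{TC}^0$ algorithm recovers $w$ from at least a $1-2^{-m}$ fraction of the elements of $S_C$.*

Together with Lemma 7, this proves Theorem 1.

### 3.1 Construction

Set
$$\Delta=12m^2,\qquad N=4m\Delta,\qquad n=mN,\qquad t_j=2j\Delta\quad(j\in[m]).$$
Let $p\le 2n$ be the least prime above $n$. The alphabet is $[m]\times\mathbb F_p$. We write a coordinate as $x_i=(\ell_i,v_i)$ and call $\ell_i$ its *label*. Indices $i\in[n]$ are viewed as distinct nonzero elements of $\mathbb F_p$.

Take a vector $h\in\mathbb N^m$ with sum $n$ and sets $A_1,\dots,A_m\subseteq\{0,1\}$. Let $S(h,A)$ consist of the strings $x$ such that:

- each label $j$ occurs exactly $h_j$ times;
- there are polynomials $f_1,\dots,f_m$ over $\mathbb F_p$ with $\deg f_j\le t_j$, $f_j(0)\in A_j$, and $v_i=f_{\ell_i}(i)$ for all $i$.

The *real solutions* form the set $S_\star=S(h,A)$ with $h_j=N$ and $A_j=\{w_j\}$ for all $j$. For $2\le k\le m$, the *decoy set* $D_k$ is $S(h,A)$ with
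$$h_{k-1}=N-\Delta,\qquad h_k=N+\Delta,\qquad h_j=N\text{ otherwise},$$
and $A_j=\{0,1\}$ for all $j$. These sets are disjoint because their label counts differ. Define
$$S_C=S_\star\cup D_2\cup\dots\cup D_m .$$

In each of these sets $h_j\ge N-\Delta>t_m$, so a string determines its polynomials. Strings therefore correspond bijectively to pairs of a label vector and a tuple of polynomials.

Fix a pinning $\sigma$. Let $a_j$ be the number of pinned coordinates with label $j$, and put $a=\sum_ja_j$. Let $F_j(b)$ be the number of polynomials of degree at most $t_j$ that pass through the pinned points of label $j$ and have constant term $b$. The bijection gives
$$Z(S(h,A),\sigma)=\frac{(n-a)!}{\prod_j(h_j-a_j)!}\ \prod_{j=1}^m\ \sum_{b\in A_j}F_j(b),\tag{1}$$
with the value $0$ if some $a_j>h_j$.

Call level $j$ *closed* if $a_j\le t_j$, and *open* otherwise. For a closed level, $F_j(0)=F_j(1)=p^{t_j-a_j}$. For an open level, at most one polynomial fits the pinned points, so $F_j(0)+F_j(1)\le1$. Call $\sigma$ *ordered* if its open levels are $\{1,\dots,\ell\}$ for some $\ell\ge0$.

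### 3.2 Analysis of the decoys

The decoys are negligible overall, but dominant under every pinning that is not ordered.

**Lemma 10.** $\sum_{k=2}^m|D_k|\le2^{-m}|S_\star|$.

*Proof.* Apply (1) to the empty pinning:
$$\frac{|D_k|}{|S_\star|}=2^m\prod_{r=1}^{\Delta}\frac{N-\Delta+r}{N+r}\le2^m\Big(1-\frac1{4m+1}\Big)^{12m^2}\le2^me^{-12m/5}\le2^{-2m}.$$
Sum over $k$ and use $m\le2^m$. ∎

**Lemma 11.** *If $\sigma$ is not ordered, then $Z(D_k,\sigma)\ge2^{3m}Z(S_\star,\sigma)$ for some $k$.*

*Proof.* Choose $k$ such that level $k-1$ is closed and level $k$ is open. Then
$$a_k-a_{k-1}>t_k-t_{k-1}=2\Delta .$$
We may assume $Z(S_\star,\sigma)>0$, so $a_j\le N$ for every $j$. Also $a_{k-1}\le t_m\le N-\Delta$. Thus $\sigma$ respects the label counts of $D_k$.

Each polynomial factor in (1) is at least as large for $D_k$ as for $S_\star$, because $w_j\in\{0,1\}$. Comparing the multinomial coefficients gives
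$$\frac{Z(D_k,\sigma)}{Z(S_\star,\sigma)}\ge\frac{(N-a_k)!\,(N-a_{k-1})!}{(N+\Delta-a_k)!\,(N-\Delta-a_{k-1})!}=\prod_{r=1}^{\Delta}\frac{N-a_{k-1}-\Delta+r}{N-a_k+r}.$$
In each factor the numerator exceeds the denominator by more than $\Delta$. The denominator is at most $N$, since $a_k>\Delta$. The product is therefore at least
$$\Big(1+\frac1{4m}\Big)^{12m^2}\ge2^{3m}.\qquad∎$$

### 3.3 The counter

> **Algorithm 1: counting the extensions of $\sigma$**
>
> 1. For every $j$, compute $a_j$, $F_j(0)$ and $F_j(1)$.
> 2. Set $\widehat Z\leftarrow\sum_{k=2}^m Z(D_k,\sigma)$, using (1).
> 3. If $\sigma$ is not ordered, return $\widehat Z$. Otherwise let $1,\dots,\ell$ be its open levels.
> 4. For each $j\le\ell$, find the bit $u_j$ with $F_j(u_j)=1$. If some $u_j$ does not exist, or $u$ is not a prefix of $w$, return $\widehat Z$.
> 5. Add to $\widehat Z$ the value of (1) for $S_\star$, taking $F_j(w_j)=1$ for $j\le\ell$ and $F_j(w_j)=p^{t_j-a_j}$ for $j>\ell$. Return $\widehat Z$.

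*Proof of Theorem 9.* The decoy counts do not involve $w$, so step 2 computes them exactly.

Suppose $\sigma$ is ordered. If the algorithm stops in step 4, some open level has $F_j(w_j)=0$, and so $Z(S_\star,\sigma)=0$. Otherwise step 5 adds exactly $Z(S_\star,\sigma)$. In both cases the output is exact.

If $\sigma$ is not ordered, the algorithm omits $Z(S_\star,\sigma)$. By Lemma 11 this is at most $2^{-3m}\widehat Z$, which gives the error bound. The empty pinning is ordered. A full assignment in $S_\star$ opens every level and is also ordered, and for any other full assignment the omitted term is zero. This proves the claims of exactness.

It remains to bound the depth. Step 1 counts labels. For each open level it selects the first $t_j+1$ pinned points and evaluates Lagrange's formula at $0$ and at the other pinned points of that label. This uses iterated sums and products modulo $p$, together with inverses, which can be found by trying all of $\mathbb F_p$. Formula (1) uses iterated multiplication and division. Step 4 is Proposition 6. All of these are in $\mathsf{TC}^0$.

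For the second property, interpolation recovers $f_j(0)=w_j$ from any element of $S_\star$. Now apply Lemma 10. ∎

*Proof of Corollary 2.* The uniform distributions on the sets $S_C$ have an $\mathsf{NC}$ approximate counter. For $\varepsilon\ge2^{-3m}$, divide the output of Algorithm 1 by $|S_C|$. For smaller $\varepsilon$, evaluate $C$ sequentially in time $\mathrm{poly}(m)\le\mathrm{polylog}(1/\varepsilon)$ and use (1). By Lemma 7, an $\mathsf{RNC}$ sampler for this family implies $\mathsf P\subseteq\mathsf{RNC}$.

Conversely, given any approximate counter, the coordinate-by-coordinate sampler is a polynomial-time function of its input and its random bits. If $\mathsf P\subseteq\mathsf{RNC}$, all of its output bits can be computed in parallel with exponentially small error. ∎

**Remark 12** (Linear schemes need large symbols). Suppose $x\in(\mathbb F^s)^n$ is a linear function of secrets $w\in\mathbb F^m$ and of uniform randomness, and that $x$ determines $w$. Suppose also that any set of coordinates determining a linear form in $w$ with last variable $w_j$, for $j\ge2$, determines $w_{j-1}$ as well. Then $s\ge m$.

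To see this, choose $T_m\supseteq\dots\supseteq T_1$, where $T_j$ is a minimal set determining a form with last variable $w_j$. Fix $i\in T_1$ and consider the coefficient vectors that the $m$ decoding functionals place on $x_i$. They are linearly independent. Otherwise, subtracting earlier functionals from some $j$th one would remove $i$ from $T_j$ without changing its last variable.

## 4 Hardness of denoising diffusion

**Theorem 13.** *For every circuit $C$ with $m$ gates there is a distribution $\mu_C$ on $[-1,1]^n$, with $n=m^{O(1)}$, that has the following properties.*

1. *An $\mathsf{NC}$ algorithm computes a function $\widehat f(C,y)$ such that, for every $t\ge0$,*
$$\mathbb E\,\|\widehat f(C,Y_t)-f(t,Y_t)\|^2\le2^{-\Omega(m)}.$$
2. *For every $0<\delta\le1$, an $\mathsf{NC}$ algorithm recovers $w$ from a sample of $\mu_C*\mathcal N(0,\delta I)$ with probability $1-2^{-\Omega(m)}$.*

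Together with Lemma 7, this proves Theorem 3. In this section we write the bits of $w$ as signs.

### 4.1 A code with a sharp threshold

Define random encodings of a sign $b$ as follows. Let $\mathcal T_0(b)=b$. Let $\mathcal T_{k+1}(b)$ consist of $100$ independent pairs $(\mathcal T_k(b'),\mathcal T_k(bb'))$, where each pair uses a fresh uniform sign $b'$. Thus $\mathcal T_k(b)$ has length $200^k$.

To *observe* a vector $X$ *at strength* $s$ is to see $sX+\sqrt s\,G$. Observing $\mathcal T_k(b)$ at strength $s$ is a symmetric channel $W_{k,s}$, and
$$W_{k+1,s}=(W_{k,s}\oplus W_{k,s})^{\otimes100}.$$
For $s'\le s$ we have $W_{k,s'}\preceq W_{k,s}$. Hence $z_k(s):=100\,\theta(W_{k,s})$ is nondecreasing in $s$.

**Lemma 14.** *There are $K=O(\log m)$, computable from $m$, and $s_*\in[0.006,1/49]$ such that:*

- $\theta(W_{K,s})\le2^{-6m}$ *for all* $s\le s_*$;
- $\theta(W_{K,s})\ge0.97$ *for all* $s\ge(1+1/m)s_*$.

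*Proof.* Parts 1–3 of Lemma 8 give
$$\frac{z_k^2}{1+z_k^2/100}\le z_{k+1}\le z_k^2.\tag{2}$$
Say that $s$ is *low*, *middle* or *high* at stage $k$ according as $z_k(s)$ lies below, in or above $[3/4,2]$. By (2), low and high strengths keep their status at later stages. By part 5, every $s<0.007$ is low at stage $0$, and every $s>1/49$ is high.

Let $s'<s$ both be middle at stage $k$. Then both are middle at all earlier stages. Since $\Gamma_s$ is equivalent to $\Gamma_{s-s'}\otimes\Gamma_{s'}$, part 4 with $W'$ the trivial channel gives
$$z_0(s)-z_0(s')\ge100\,(1-2\theta(\Gamma_{s'}))\,\theta(\Gamma_{s-s'})\ge50(s-s').$$

For $i<k$, write $z=z_i(s)$ and $z'=z_i(s')$. Upgrade the $100$ factors of $W_{i+1,s'}$ from strength $s'$ to strength $s$, one at a time. By parts 1 and 2, the other $99$ factors always form a channel $R$ with $\theta(R)\le z^2/100$. Part 4 then yields
$$z_{i+1}(s)-z_{i+1}(s')\ge\Big(1-\frac{z^2}{50}\Big)(z+z')(z-z')\ge\frac43(z-z').$$
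Since $z_k(s)\le2$, we conclude that $s-s'\le\frac1{25}(3/4)^k$.

Fix the least $k$ with $(4/3)^k\ge12m$. The middle strengths at stage $k$ then have diameter at most $1/(300m)$. Let $\bar s\in[0.007,1/49]$ be the supremum of the low strengths at this stage, and put
$$s_*=\frac{\bar s}{1+1/(3m)} .$$
Then $s_*$ is low. The interval $(\bar s,(1+1/m)s_*]$ contains no low strength, and its length is at least $\bar s/(2m)>1/(300m)$. Its right endpoint is therefore high.

Finally, take $K=k+\lceil\log_2(16m)\rceil$. By (2), a low strength has $z_K\le(3/4)^{16m}\le2^{-6m}$. For a high strength, (2) gives the successive lower bounds $3.8,\ 12,\ 59,\ 97$, and it preserves the last one. ∎

Let $P_b$ be the law of $m$ independent copies of $\mathcal T_K(b)$. This is a distribution on sign vectors of length $m\cdot200^K=m^{O(1)}$. If $X\sim P_b$ is observed at any strength, its posterior mean given the observation $y$ is
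$$g_b(y)=\frac{\mathbb E_{P_b}[Xe^{\langle y,X\rangle}]}{\mathbb E_{P_b}[e^{\langle y,X\rangle}]}.$$

Follow the recursive definition of $\mathcal T_K$, with a chosen coordinate fixed to either sign. This expresses the relevant partition functions as circuits of logarithmic depth that only add and multiply the positive numbers $e^{\pm y_i}$ and constants. Floating-point evaluation with polynomially many bits therefore computes $g_b$ to exponentially small error in $\mathsf{NC}$. The same holds for the posterior mean of $b$ given any one copy.

**Lemma 15.** *Let $X\sim P_b$ be observed at strength $s$, giving $Y$.*

1. *If $s\ge(1+1/m)s_*$, an $\mathsf{NC}$ algorithm recovers $b$ with failure probability at most $e^{-m/4}$.*
2. *If $s\le s_*$, then $\mathbb E\,|g_{+,i}(Y)-g_{-,i}(Y)|\le44\cdot2^{-2m}$ for every coordinate $i$.*

*Both statements hold for either value of $b$.*

*Proof.* For the first part, let $M$ be the posterior mean of $b$ given one copy. By symmetry, the law of $bM$ given $b$ does not depend on $b$. Markov's inequality and Lemma 14 give
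$$\Pr[bM\le1/2]\le4\,\mathbb E(b-M)^2\le0.12 .$$
Approximate each copy's $M$ within $1/4$ and take the majority of the signs. Hoeffding's inequality gives the bound.

For the second part, write $\mathbb E_\pm$ for expectation under $b=\pm1$, and let $Y^*$ be an observation at strength $s_*$. By Lemma 14 and part 2 of Lemma 8, the channel $b\mapsto Y^*$ has $\theta\le m2^{-6m}\le2^{-4m}$. Hence every randomized function $\phi$ of $Y^*$ with $|\phi|\le1$ satisfies
$$|(\mathbb E_+-\mathbb E_-)\phi|\le2\sqrt\theta\le2\cdot2^{-2m}.\tag{3}$$
This includes functions of $Y$, which can be simulated from $Y^*$.

Put $h=\operatorname{sgn}(g_{+,i}-g_{-,i})$. Since $\mathbb E_\pm[X_ih(Y)]=\mathbb E_\pm[g_{\pm,i}h]$, we have
$$\mathbb E_+|g_{+,i}-g_{-,i}|=(\mathbb E_+-\mathbb E_-)[X_ih(Y)]-(\mathbb E_+-\mathbb E_-)[g_{-,i}h].$$
The last term is bounded by (3).

In the first term, average over the noise in coordinate $i$. This replaces $X_ih(Y)$ by $A(Y_{-i})+X_iB(Y_{-i})$, where $|A|,|B|\le1$. Next, $\mathbb E[\operatorname{sgn}Y_i^*\mid X]=\kappa X_i$, where
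$$\kappa=\mathbb E\operatorname{sgn}(\sqrt{s_*}+G_1)\ge1/20 .$$
Simulate $Y_{-i}$ from $Y^*_{-i}$ and replace $X_i$ by $\operatorname{sgn}(Y^*_i)/\kappa$. Both expectations are unchanged, and the result is a randomized function of $Y^*$ bounded by $21$. By (3), the total is at most $(42+2)\,2^{-2m}$. The case $b=-1$ is the same. ∎

### 4.2 The denoiser

*Proof of Theorem 13.* Let $c_j=(1+1/m)^{-j}\in[1/e,1]$. Let $\mu_C$ be the law of
$$(c_1X^{(1)},\dots,c_mX^{(m)}),\qquad X^{(j)}\sim P_{w_j}\text{ independently}.$$
Write $y^{(j)}$ for the $j$th block of $y$. Then $c_jY_t^{(j)}$ is an observation of $X^{(j)}$ at strength $s_j=tc_j^2$, and block $j$ of $f(t,y)$ is $c_j\,g_{w_j}(c_jy^{(j)})$.

The algorithm applies the decoder of Lemma 15 to every $c_jy^{(j)}$. By Proposition 6, it finds the longest prefix of the decoded string that is a prefix of $w$, and extends it by one correct bit if it is not all of $w$. It fills the remaining positions with $+1$. Call the resulting string $u$. Block $j$ of the output is $c_j\,g_{u_j}(c_jy^{(j)})$.

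Fix $t$. Consecutive strengths decrease by a factor larger than $1+1/m$. Hence there is an $\ell\ge0$ such that
$$s_j\ge(1+1/m)s_*\ \text{ for }j\le\ell,\qquad s_j\le s_*\ \text{ for }j\ge\ell+2 .$$
Except with probability $me^{-m/4}$, the first $\ell$ bits are decoded correctly. In that case $u_j=w_j$ for all $j\le\ell+1$, so errors occur only in blocks with $s_j\le s_*$. Each coordinate of the error is at most $2$ in absolute value. By Lemma 15, the mean squared error is at most
$$4nm\,e^{-m/4}+88n\,2^{-2m}=2^{-\Omega(m)},$$
up to an exponentially small rounding error. This proves the first property.

A sample of $\mu_C*\mathcal N(0,\delta I)$ is distributed as $Y_t/t$ with $t=1/\delta\ge1$. At this time every $s_j\ge e^{-2}>(1+1/m)s_*$. Lemma 15 therefore recovers all of $w$ except with probability $me^{-m/4}$. ∎

## 5 Hardness of search

An *independence system* is a nonempty family of subsets of a ground set $U$ that is closed under taking subsets.

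**Theorem 16.** *For every circuit $C$ with $m$ gates there is an independence system on $m^{O(1)}$ elements such that independence can be tested in $\mathsf{NC}$, and $w$ can be computed in $\mathsf{NC}$ from any maximal independent set.*

This proves Theorem 4. We use a family of blocks with a list-decoding property, whose proof is in Section 6. For $J\subseteq U$ and $B\subseteq U$, let $d_B(J)=|J\cap B|/|B|$.

**Lemma 17.** *Let $\gamma=1/(4m)$. There is a set $U$ of size $m^{O(1)}$, with $\mathsf{NC}$-computable blocks $B(u)\subseteq U$ indexed by binary strings of length at most $m$, such that:*

1. $|B(u)|\le|U|/(8m)$ *for every* $u$;
2. *given $J\subseteq U$, an $\mathsf{NC}$ algorithm outputs a list containing every $u$ with $|d_{B(u)}(J)-d_U(J)|>\gamma$.*

*Proof of Theorem 16.* Put $B_j=B(w_{\le j})$. Declare $J$ independent if
$$d_{B_j}(J)\le\frac{j}{2m}\qquad\text{for all }j\in[m].$$

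To test $J$, compute the list. Let $\ell$ be the length of the longest listed prefix of $w$, or $0$ if there is none. If $\ell\ge m-1$, Proposition 6 gives all of $w$, and we check every constraint.

Otherwise we know $w_{\le\ell+1}$, and we check the first $\ell+1$ constraints. If they hold, so do the others. Indeed, no prefix longer than $\ell$ is listed, so for $j\ge\ell+2$,
$$d_{B_j}(J)\le d_U(J)+\gamma\le d_{B_{\ell+1}}(J)+2\gamma\le\frac{\ell+2}{2m}\le\frac j{2m}.$$

A maximal independent set $J$ contains every element outside $\bigcup_jB_j$, so $d_U(J)\ge7/8$. It also satisfies $d_{B_m}(J)\le1/2$. Hence $w$ is on the list for $J$, and Proposition 6 identifies it. ∎

## 6 Deferred proofs

*Proof of Lemma 8.* In $W\oplus R$ the two inputs are independent uniform signs. The two outputs are therefore independent, and the posterior mean is $M_WM_R$. This gives part 1 and symmetry.

In $W\otimes R$, the pair of outputs has density $1+M_WM_R$ with respect to the product of its marginals. The posterior mean is
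$$\frac{M_W+M_R}{1+M_WM_R}.$$
Negating both variables preserves the density and negates this mean, which gives symmetry. A direct calculation also shows that
$$1-\theta(W\otimes R)=\mathbb E\,\Psi(M_W),\qquad\text{where}\quad\Psi(x)=\mathbb E\,\frac{(1-x^2)(1-M_R^2)}{1+xM_R}.$$

By the symmetry of $R$, the denominator in $\Psi$ may be replaced by $1-x^2M_R^2$. So $\Psi(x)\ge(1-x^2)(1-\theta(R))$, which gives part 2.

Using symmetry again, together with the convexity of $r\mapsto(1+r)^{-3}$,
$$\Psi''(x)=-2\,\mathbb E\,\frac{(1-M_R^2)^2}{(1+xM_R)^3}\le-2\,\mathbb E(1-M_R^2)^2\le-2(1-2\theta(R)).$$
Thus $\Psi(x)+(1-2\theta(R))x^2$ is concave. If $W'\preceq W$, then $M_{W'}$ is a conditional expectation of $M_W$, and Jensen's inequality gives part 4.

For any function $L$ of a channel's output, Cauchy–Schwarz gives $\theta\ge(\mathbb E\,bL)^2/\mathbb EL^2$. For $W^{\otimes N}$, take $L$ to be the sum of the $N$ individual posterior means. Each has conditional mean $b\,\theta(W)$ given $b$, so
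$$\mathbb E\,bL=N\theta(W),\qquad\mathbb EL^2=N\theta(W)+N(N-1)\theta(W)^2 .$$
This gives part 3.

For $\Gamma_s$, taking $L=Y$ gives the lower bound in part 5. The upper bound follows from $M=\tanh Y$ and $\mathbb EY^2=s+s^2$. Finally, the sum of the two outputs of $\Gamma_s\otimes\Gamma_{s'}$ is a sufficient statistic, and it is distributed as the output of $\Gamma_{s+s'}$. ∎

*Proof of Lemma 17.* We concatenate a Reed–Solomon code with a Hadamard code and follow Sudan's decoder [Sud97, STV01].

Let $Q$ be the least prime that is at least $8m$. Put $L=4Q/\gamma^2$ and $D=4L/\gamma$, and let $p$ be the least prime above $4Dm/\gamma$. Let $\iota:\mathbb F_p\to\mathbb F_Q^k$ be the base-$Q$ expansion, with $k$ minimal. For a string $u$, define
$$f_u(A)=A^{|u|}+\sum_iu_iA^{i-1}\in\mathbb F_p[A].$$
Distinct strings give distinct polynomials of degree at most $m$. Set
$$U=\mathbb F_p\times\mathbb F_Q^k\times\mathbb F_Q,\qquad B(u)=\{(a,\alpha,y):y=\langle\alpha,\iota(f_u(a))\rangle\}.$$
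Then $|B(u)|=|U|/Q$, which is the first property.

For $v\in\mathbb F_p$, let $\phi_v(\alpha,y)=Q\cdot\mathbf 1[y=\langle\alpha,\iota(v)\rangle]-1$. Under the uniform distribution on $(\alpha,y)$, these functions are orthogonal and have squared norm $Q-1$. Given $J$, define
$$e_a(v)=\mathbb E_{\alpha,y}[\mathbf 1_J(a,\alpha,y)\,\phi_v(\alpha,y)].$$
This is a difference of two densities, so it lies in $[-1,1]$. Moreover,
$$d_{B(u)}(J)-d_U(J)=\mathbb E_a\,e_a(f_u(a)).$$

Call $(a,v)$ *heavy* if $|e_a(v)|\ge\gamma/2$. Bessel's inequality gives $\sum_ve_a(v)^2\le Q$, so there are at most $Lp$ heavy points. If $u$ must be listed, then $(a,f_u(a))$ is heavy for more than $\gamma p/2$ values of $a$.

Find a nonzero polynomial $R(A,V)$ that vanishes on all heavy points and has $\deg_AR\le\gamma p/4$ and $\deg_VR\le D$. One exists because more than $Lp$ monomials are available, and finding it is linear algebra. For each $u$ that must be listed, $R(A,f_u(A))$ has degree at most $\gamma p/4+Dm<\gamma p/2$. It therefore vanishes identically.

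It remains to find these roots in parallel. Let $r\le D<p$ be the multiplicity of $f_u$ as a root of $R$. Then $f_u$ is a simple root of $\partial_V^{r-1}R$. The polynomial $(\partial_V^rR)(A,f_u(A))$ is nonzero and has degree less than $p$, so it is nonzero at some $a\in\mathbb F_p$. Starting from $r$, $a$ and the value $f_u(a)$, Newton iteration computes $f_u$ modulo $(A-a)^{m+1}$ in $O(\log m)$ rounds of power series arithmetic. Try all $Dp^2$ triples in parallel, and output every string $u$ whose polynomial $f_u$ is among the results. ∎
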